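# Four Willmore spheres in pinched three-spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every 2/3-pinched metric on $S^3$ contains at least four embedded spheres that are critical for the conformal Willmore energy $\frac12\int|A^\circ|^2$. The same holds for every smooth metric in an explicit $C^1$-neighbourhood of the round metric. The number four is optimal for spheres of low energy. The proof combines the Willmore flow with the Borsuk–Ulam theorem.

## 1. Introduction

For an immersed surface $f:\Sigma\to(M^3,g)$ with trace-free second fundamental form $A^\circ$, put
$$I(f)=I_g(f)=\frac12\int_\Sigma|A^\circ|^2\,d\mu .$$
This energy depends only on the conformal class of $g$. A *Willmore sphere* is a smooth immersion of $S^2$ that is critical for $I$. We count immersions up to reparametrization, ignoring orientation. The unit round metric on $S^3$ is $g_0$.

**Previous results.** Carlotto and Mondino [CM] showed that $g_0+\varepsilon h$ has at least one embedded Willmore sphere when $h$ is analytic and $|\varepsilon|<\bar\varepsilon(h)$. For smooth $h$ they also require that the linearized trace-free Ricci tensor does not vanish identically. Their spheres are small graphs over round spheres. To my knowledge this is still the best general existence theorem for this problem on $S^3$.

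Mondino [Mo] treated perturbations of $\mathbb R^3$, and Rodrigues [R] recently observed that great spheres are Willmore in every Berger metric. The existence theorems of [KMS, LM, MR] proceed by minimization, with a modified functional or a constraint. Unconstrained minimization does not help here, since small geodesic spheres show that $\inf I=0$.

**New results.**

**Theorem 1.** *Let $g$ be a smooth metric on $S^3$ satisfying one of the following:*

*(a) $\frac23\le\sec_g\le1$;*

*(b) $g_0\le g\le\frac32g_0$ and $|\nabla^{g_0}g|_{g_0}\le\frac18$.*

*Then $(S^3,g)$ contains at least four distinct embedded Willmore spheres, each with $I<4\pi/3$.*

The conclusion passes to all conformal metrics. Applying (b) to $\frac98g$, it holds for every smooth $g=g_0+h$ with $|h|,|\nabla h|\le\frac19$. Thus analyticity and nondegeneracy are removed from [CM], the neighbourhood becomes uniform and explicit, and one sphere becomes four. Part (a) involves no reference metric at all.

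Theorem 1 follows from a general criterion, which needs some definitions. A sequence of immersions $f_j:S^2\to(S^3,g)$ *shrinks with shape $\hat f$* if there are $\lambda_j\to\infty$ and normal coordinate charts $\xi_j$ such that, after reparametrization, $\lambda_j\xi_j\circ f_j$ converges smoothly to an immersion $\hat f:S^2\to\mathbb R^3$. We use the same term for a smoothly convergent sequence of metrics.

A *sweepout* is a family of smooth closed balls $\Omega_z\subset S^3$, indexed by $z=(x,\tau)\in S^3\times(-1,1)$, such that:

- the oriented spheres $\partial\Omega_z$ depend continuously on $z$ in $C^\infty$;
- $\Omega_{-z}$ is the closure of $S^3\setminus\Omega_z$;
- every sequence $\partial\Omega_{z_j}$ with $\tau_j\to-1$ has a shrinking subsequence.

Consider also the following condition, which holds when $\sec_g>0$ by the Gauss equation and Bonnet–Myers.

**(U)** $(S^3,g)$ contains no complete, connected, noncompact, totally umbilic immersed surface with bounded mean curvature.

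**Theorem 2.** *Suppose that $g$ satisfies (U) and has a sweepout with $I(\partial\Omega_z)\le\Lambda<4\pi$ for all $z$. Then either there are four Willmore spheres with distinct energies in $(0,\Lambda]$, or the union of the Willmore spheres with $I\le\Lambda$ is dense in $S^3$. In the second case there are infinitely many.*

The next theorem recovers the graphical description in [CM] and shows that four is sharp. Regard $S^3$ as the unit quaternions and $S^2$ as the imaginary unit quaternions. Let
$$\sigma=\langle\bar x\,dx,\mathbf i\rangle,\qquad P(x)=x_0^2-x_1^2+2x_2^2-2x_3^2 .$$

**Theorem 3.** *Fix $\Lambda\in[4\pi/3,4\pi)$.*

*(i) Let $g_j\to g_0$ smoothly, and let $f_j$ be $g_j$-Willmore spheres with $I\le\Lambda$. For large $j$, $f_j$ can be parametrized as*
$$\Theta\mapsto p_j\exp\big((\rho_j+w_j(\Theta)\sin\rho_j)\Theta\big),\tag{1}$$
*where $p_j\in S^3$, $\rho_j\in(0,\pi)$ and $w_j\to0$ in $C^\infty(S^2)$.*

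*(ii) For all sufficiently small $\varepsilon,\delta\neq0$, the analytic metric $g_0+\varepsilon(1+\delta P)\sigma^2$ has exactly four Willmore spheres with $I\le\Lambda$.*

Existence for an arbitrary metric on $S^3$ is not settled here.

The blow-up analysis follows the strategy of Kuwert and Schätzle [KS1, KS2]. Related flows in Riemannian manifolds were studied by Link [L] and Magni [Ma]. The counting argument is of Lusternik–Schnirelmann type. Section 7 uses a Lyapunov–Schmidt reduction, as in [CM], but no result of that paper is used.

## 2. Compactness

We write $A=g(\nabla\nu,\cdot)$ and $H=\operatorname{tr}A$. The Gauss equation is
$$K=\bar K+\tfrac14H^2-\tfrac12|A^\circ|^2,\tag{2}$$
where $\bar K$ is the ambient sectional curvature of the tangent plane.

Under a normal variation $v\nu$, the shape operator changes by $-\nabla^2v-v(A^2+R(\cdot,\nu)\nu)$, and $d\mu$ changes by $vH\,d\mu$. Hence
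$$\delta I=-\int\mathcal Wv\,d\mu,\qquad \mathcal W=\operatorname{div}\operatorname{div}A^\circ+\tfrac12H|A^\circ|^2+\langle\mathrm{Ric},A^\circ\rangle .\tag{3}$$
By the Codazzi equation, $\mathcal W-\frac12\Delta H$ is a polynomial in $A$, $\mathrm{Ric}$ and $\nabla\mathrm{Ric}$.

We use the following published results. In $\mathbb R^3$ we write $W=\frac14\int H^2$, so that $W=I+4\pi$ for spheres.

**(F1)** An immersed sphere in $\mathbb R^3$ or $(S^3,g_0)$ with $I<4\pi$ is embedded [LY]. If it is also Willmore, it is round [B].

**(F2)** A complete, connected, oriented surface with $\int K^-<\infty$ has finite topology and $K\in L^1$ [H]. Suppose it is also noncompact and isometrically immersed in $\mathbb R^3$ with $A\in L^2$. Then the immersion is proper, its ends have integer multiplicities $m_i\ge1$, its area density at infinity is $\sum m_i$, and
$$\int K=2\pi\Big(2-2\,\mathrm{genus}-\sum(m_i+1)\Big)\in4\pi\mathbb Z .$$
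See [Wh] and [MS, §4].

**(F3)** Consider a properly embedded noncompact Willmore surface in $\mathbb R^3$ with $A\in L^2$ and density less than two at infinity. Its inversion about a point off the surface closes up to a smooth Willmore surface, and $W$ increases by $4\pi$ [KS2, Lemma 4.1].

**(F4)** The Willmore flow of a sphere in $\mathbb R^3$ with $W<8\pi$ exists for all time. Up to reparametrization, it converges smoothly to a round sphere [KS2, Theorem 5.2].

The first lemma combines these facts in a known way; compare [KS2, BLM].

**Lemma 4.** *A complete, connected, oriented Willmore surface in $\mathbb R^3$ with $I<4\pi$ is a plane or a round sphere.*

*Proof.* If the surface is compact, then $4\pi\le W=I+2\pi\chi$. So it is a sphere, and (F1) applies.

Suppose it is noncompact. By (2), $\int K^-\le I<4\pi$. So $K\in L^1$, and (2) gives $A\in L^2$. Since $\int K>-4\pi$, (F2) forces genus zero, a single end of multiplicity one, and $\int K=0$. Thus $W=I<4\pi$.

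Simon's monotonicity formula [S] bounds the multiplicity of each point by $1+W/4\pi<2$, so the surface is embedded. By (F3) and (F1), its inversion is a round sphere. Hence it is a plane. ∎

For a closed immersed surface define
$$Q_0(f)=\max_{0\le k\le3}\ \sup|\nabla^kA|^{1/(k+1)},\qquad Q(f)=\max\{1,Q_0(f)\}.$$

**Lemma 5.** *Let $g_j\to g$ smoothly, where $g$ satisfies (U). Let $f_j$ be immersed spheres with $I_{g_j}(f_j)\le\Lambda<4\pi$, and put $\lambda_j=Q(f_j)$. Suppose that, in the metrics $\lambda_j^2g_j$, each $\sup|\nabla^kA|$ is bounded and $\sup|\mathcal W|\to0$. Then a subsequence either converges smoothly, after reparametrization, to a Willmore sphere of $g$, or shrinks with round shape and scale factors $\lambda_j$.*

*Proof.* The bounds give uniform local graph representations. So for any choice of base points, a subsequence of the rescaled immersions converges smoothly, in the pointed Cheeger–Gromov sense, to a complete connected oriented Willmore immersion with $I\le\Lambda$. No area bound is needed for this. If the limit is compact, the convergence is global.

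Suppose $\lambda_j\to\infty$ along a subsequence. Choose base points where $Q_0$ is attained. The limit lies in $\mathbb R^3$ and is not a plane. By Lemma 4 it is a round sphere.

Suppose instead that $\lambda_j$ is bounded, so that no rescaling is needed. It suffices to bound the intrinsic diameters. If they were unbounded, the surfaces would contain arbitrarily many disjoint intrinsic balls of arbitrarily large radius. We could then choose balls with radii tending to infinity and energies tending to zero. The limit based at their centres would violate (U). ∎

## 3. The flow

Consider the flow
$$\partial_tf=\mathcal W\nu,\qquad\text{along which}\qquad \frac d{dt}I=-\int\mathcal W^2\,d\mu .\tag{4}$$
It is independent of the choice of normal and commutes with reparametrizations. It is also invariant under $(g,t)\mapsto(\lambda^2g,\lambda^4t)$.

For normal graphs, (4) is a quasilinear parabolic equation of fourth order. So every immersed sphere has a unique maximal smooth solution on an interval $[0,T)$; see [HP, MM]. We also use continuous dependence, which follows from the linear theory and the implicit function theorem. If the initial immersions and ambient metrics converge smoothly, then on each compact time interval of the limit flow the solutions eventually exist and converge smoothly.

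We write $Q(t)=Q(f(t))$ and $I(t)=I(f(t))$.

**Lemma 6.** *Let $\lambda\ge1$, and suppose $Q\le2\lambda$ on $[t-\lambda^{-4},t]$. Then $|\nabla^kA|\le C_k\lambda^{k+1}$ on $[t-\frac12\lambda^{-4},t]$ for every $k$. The constants are uniform for $g$ in a $C^\infty$-compact set. In particular, if $Q$ is bounded on $[0,T)$, then $T=\infty$.*

*Proof.* Rescale by $\lambda$. The ambient geometry is uniformly bounded, and so are $\nabla^kA$ for $k\le3$. Hence $\mathcal W$ and $\nabla\mathcal W$ are bounded. These control the time derivatives of the position, the normal and the induced metric.

Each point in the later half of the interval therefore has a backward space-time neighbourhood, of uniform size, in which the flow is a graph $u$ in normal coordinates. The function $u$ is bounded in $C^5$ in space, and $u_t$ is bounded. By interpolation, its spatial derivatives up to order four are uniformly Hölder continuous in space and time. It solves a uniformly parabolic equation
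$$u_t+a^{ijkl}(x,u,Du)D_{ijkl}u=b(x,u,Du,D^2u,D^3u).$$
Differentiating in space and applying interior Schauder estimates repeatedly gives the bounds.

If $Q$ is bounded and $T<\infty$, these bounds show that $f(t)$ converges smoothly to an immersion as $t\to T$. This contradicts maximality. ∎

For the rest of Sections 3 and 4, $g$ satisfies (U), and all flows are maximal flows of spheres with $I(0)\le\Lambda<4\pi$. Put
$$e=\lim_{t\to T}I(t),\qquad \ell(t)=Q(t)^{-4}.$$
Call a time $t$ *$\eta$-good* if
$$t>\ell(t),\qquad Q<2Q(t)\ \text{ on }[t-\ell(t),t],\qquad I(t-\ell(t))<e+\eta .\tag{5}$$

**Lemma 7.** *(i) Every flow has an $\eta$-good time for every $\eta>0$.*

*(ii) If $t_j$ is $\eta_j$-good for a flow $f_j$ and $\eta_j\to0$, then the immersions $f_j(t_j)$ satisfy the hypotheses of Lemma 5.*

*(iii) If $e>0$, then $e$ is the energy of a Willmore sphere.*

*Proof.* (i) If $Q$ is unbounded, take $t_j\to T$ with $Q(t_j)=\max_{[0,t_j]}Q\to\infty$. If $Q$ is bounded, then $T=\infty$, and we take $t_j\to\infty$ with $Q(t_j)\to\limsup_{t\to\infty}Q$. In both cases $t_j-\ell(t_j)\to T$, and (5) holds for large $j$.

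(ii) Rescale by $Q(f_j(t_j))$ and translate $t_j$ to $0$. Lemma 6 bounds all derivatives of $A$ on $[-\frac12,0]$. Thus $\mathcal W$ is uniformly Lipschitz in space and time there, and small intrinsic balls of radius $r$ have area at least $cr^2$. By (4),
$$\int_{-1}^0\int\mathcal W^2\,d\mu\,dt<\eta_j .$$
It follows that $\sup|\mathcal W|\to0$ at time $0$.

(iii) Apply (i), (ii) and Lemma 5 to a single flow. The energies $I(t_j)$ tend to $e$. Shrinking with round shape would force $e=0$. ∎

## 4. Proof of Theorem 2

Suppose both alternatives fail. Then the Willmore spheres with $I\le\Lambda$ have at most three positive energies, and they all miss some small open round ball $B$.

Choose a 3-form $\omega$ supported in $B$ with $\int\omega=1$. For an oriented immersed sphere $f$, define
$$V(f)=\int_{D^3}F^*\omega\in\mathbb R/\mathbb Z,$$
where $F:D^3\to S^3$ is any smooth extension of $f$. This is well defined and continuous, and it changes sign with the orientation. Since $S^3\setminus B$ is contractible, $V$ vanishes on every Willmore sphere with $I\le\Lambda$. Coning off in normal coordinates shows that $V\to0$ along shrinking sequences.

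**Step 1. There is $\eta>0$ such that, if $t$ is $\eta$-good for a flow $f$, then $V(f(s))\ne\frac12$ for all $s\in[t,T)$.**

We first claim that, for some $\eta$, every $\eta$-good time $t$ has the following property: the time $t'=t+2\ell(t)$ is less than $T$ and is $\eta$-good, and $V\neq\frac12$ on $[t,t']$.

Otherwise there are counterexamples $(f_j,t_j)$ with $\eta_j\to0$. By Lemmas 7 and 5, a subsequence of $f_j(t_j)$ converges to a Willmore sphere or shrinks with round shape. In either case the limit, after rescaling in the second case, is a compact stationary solution of (4). By continuous dependence, $f_j$ exists on $[t_j,t_j']$ for large $j$. Moreover, uniformly for $s$ in this interval,
$$Q(f_j(s))/Q(f_j(t_j))\to1,\qquad V(f_j(s))\to0 .$$
In particular $t_j'-\ell(t_j')>t_j$ for large $j$. Since the energy is nonincreasing, $t_j'$ is $\eta_j$-good. This contradiction proves the claim.

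Now iterate the claim. The resulting times tend to $T$, because $\ell$ has a positive lower bound on compact subintervals of $[0,T)$. This proves Step 1.

Step 1 remains true if $\eta$ is decreased. We take $\eta$ smaller than every positive energy of a Willmore sphere with $I\le\Lambda$.

**Step 2. An odd sign function.**

Let $f_z$ be the flow starting at $\partial\Omega_z$, and let $e(z)$ be its limiting energy. The function $e$ is even. By Lemma 7(iii), it takes at most three nonzero values.

Let $v(z,t)\in\mathbb R$ be the continuous lift of $V(f_z(t))-\frac12$ with
$$v(z,0)=\int_{\Omega_z}\omega-\tfrac12 .$$
It is jointly continuous. Uniqueness of lifts gives $v(-z,t)=-v(z,t)$.

By Step 1, $v(z,\cdot)$ has no zero from any $\eta$-good time onwards. Let $\operatorname{sg}(z)\in\{\pm1\}$ be its sign there. Then $\operatorname{sg}$ is odd.

*The restriction of $\operatorname{sg}$ to each level set of $e$ is continuous.* Indeed, let $z_j\to z$ with $e(z_j)=e(z)$, and let $t$ be $\eta$-good for $f_z$. The inequalities (5) are strict, so $t$ is $\eta$-good for $f_{z_j}$ when $j$ is large. Also $v(z_j,t)\to v(z,t)\ne0$.

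**Step 3. Near $\tau=-1$, the function $e$ vanishes and $\operatorname{sg}$ is constant.**

Let $\tau_j\to-1$. Pass to a subsequence along which $\partial\Omega_{z_j}$ shrinks with shape $\hat f$ and scale factors $\lambda_j$. Then $I(\hat f)\le\Lambda$.

By (F4), along the Euclidean flow of $\hat f$ we have $I\to0$ and $Q_0\to Q_\infty>0$. Choose $\hat t>2Q_\infty^{-4}$ so large that
$$I<\eta\quad\text{and}\quad |Q_0/Q_\infty-1|<\tfrac1{10}\qquad\text{on }[\hat t-2Q_\infty^{-4},\hat t].$$
Apply continuous dependence to the rescaled metrics. For large $j$, the time $t_j=\lambda_j^{-4}\hat t$ is $\eta$-good for $f_{z_j}$. Also $e(z_j)<\eta$, which forces $e(z_j)=0$.

Furthermore, $V(f_{z_j}(s))\to0$ uniformly on $[0,t_j]$. So $v(z_j,\cdot)$ never vanishes, and $\operatorname{sg}(z_j)$ is the sign of $v(z_j,0)$.

The sequence was arbitrary. Hence on some set $S^3\times(-1,\tau_0)$ we have $e=0$, $v(\cdot,0)\ne0$ and $\operatorname{sg}=\operatorname{sign}v(\cdot,0)$. This set is connected, so $\operatorname{sg}$ is constant on it.

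**Step 4. Conclusion.**

Compactify $S^3\times(-1,1)$ by two points to obtain $S^4$, with $z\mapsto-z$ as the antipodal map. By Step 3 and symmetry, $e$ and $\operatorname{sg}$ extend to be constant near each pole.

The function $e$ has $m\le4$ nonempty level sets $L_i$. Write $L_i=L_i^+\sqcup L_i^-$ according to $\operatorname{sg}$, so that $L_i^-=-L_i^+$. The functions
$$\varphi_i(z)=\operatorname{dist}(z,L_i^-)-\operatorname{dist}(z,L_i^+)$$
are continuous and odd. By Steps 2 and 3, $\varphi_i$ has no zero on $L_i$. Thus $(\varphi_i):S^4\to\mathbb R^m$ is an odd continuous map without zeros. This contradicts the Borsuk–Ulam theorem. ∎

## 5. Proof of Theorem 1(a)

Rescale so that $1\le\sec\le k^2$, where $k=\sqrt{3/2}$. Condition (U) holds. We use the comparison theorems in [CE]. By Klingenberg's theorem, the injectivity radius is at least $\pi/k=2.565\ldots$.

Suppose the principal curvatures of a sphere satisfy $|\kappa_1-\kappa_2|\le m<1$. By (2), $K\ge1-m^2/4$. Gauss–Bonnet then bounds the area and gives
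$$I\le4\pi\,\frac{m^2/4}{1-m^2/4}<\frac{4\pi}3 .\tag{6}$$
We construct a sweepout for which this holds with $m=0.94$.

**A Hessian estimate.** Let $d_p$ be the distance from $p$, and let $u_p=-\cos d_p$. Where $0<d_p<\pi/k$, Hessian comparison gives
$$-\psi(d_p)\,g\le\nabla^2u_p+u_pg\le0,\qquad\psi(r)=\cos r-k\sin r\cot kr .\tag{7}$$
We have $\psi\ge0$ and $\psi(0+)=0$. With $y=k\cot kr$, differentiation gives
$$\psi'=(k^2-1)\sin r-y\psi,\qquad \psi''=(2k^2-1+2y^2)\psi .$$
So $\psi$ is convex and increasing.

Put $D=2.56$ and $R=\frac{3\pi}2-D=2.152\ldots$. Both are less than $\pi/k$, and
$$\psi(\pi/2)<0.46,\qquad\psi(R)<1.31,\qquad\sin(D/2)>0.95 .\tag{8}$$

For $r\le\pi/2$, convexity gives $\psi(r)\le\frac{2r}\pi\psi(\frac\pi2)\le\psi(\frac\pi2)\sin r$. So geodesic spheres of radius $r\le\pi/2$ satisfy $|\kappa_1-\kappa_2|\le\psi(r)/\sin r<0.46$.

**Interpolating spheres.** Let $d(p,q)\ge D$ and $s\in[0,1]$, and put
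$$\phi_s=s\,u_p-(1-s)u_q .$$
Triangles have perimeter at most $2\pi$, so $D\le d_p+d_q\le2\pi-D$. On $\{\phi_s=0\}$ we have $\cos d_p\cos d_q\ge0$, and therefore
$$|d_p-\tfrac\pi2|+|d_q-\tfrac\pi2|\le\pi-D .$$
Both distances thus lie in $[\pi-R,R]$. In particular, near its zero set $\phi_s$ is smooth in all variables.

Toponogov's hinge theorem gives $u_pu_q+\langle\nabla u_p,\nabla u_q\rangle\le\cos D$. Also $u_p^2+|\nabla u_p|^2=1$, and likewise for $q$. Hence on the zero set
$$|\nabla\phi_s|^2=\phi_s^2+|\nabla\phi_s|^2\ge s^2+(1-s)^2-2s(1-s)\cos D\ge\sin^2(D/2).$$
So the sets $\{\phi_s\le0\}$ form a smooth isotopy from $\bar B(p,\frac\pi2)$ at $s=1$ to $S^3\setminus B(q,\frac\pi2)$ at $s=0$. By (7), their boundaries satisfy
$$|\kappa_1-\kappa_2|\le\frac{s\psi(d_p)+(1-s)\psi(d_q)}{\sin(D/2)} .$$

If both distances are at most $\pi/2$, the numerator is at most $\psi(\pi/2)$. Otherwise both are at least $\pi/2$. Since $s|\cos d_p|=(1-s)|\cos d_q|$, the larger weight then goes with the smaller distance. By monotonicity and convexity, the numerator is at most
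$$\tfrac12\big(\psi(d_p)+\psi(d_q)\big)\le\tfrac12\big(\psi(\tfrac\pi2)+\psi(d_p+d_q-\tfrac\pi2)\big)\le\tfrac12\big(\psi(\tfrac\pi2)+\psi(R)\big).$$
By (8), $|\kappa_1-\kappa_2|<0.885/0.95<0.94$.

**The sweepout.** For $x\in S^3$ with $d(x,-x)\ge D$, set $p(x)=x$. Otherwise, extend the unique minimizing geodesic from $-x$ to $x$ equally at both ends to length $D$, and let $p(x)$ be the endpoint beyond $x$. Since $D$ is less than the injectivity radius, $p$ is continuous and $d(p(x),p(-x))\ge D$.

With $p=p(x)$ and $q=p(-x)$, define
$$\Omega_{x,\tau}=\begin{cases}\bar B(p,\pi(1+\tau)),&-1<\tau\le-\frac12,\\ \{\phi_{1/2-\tau}\le0\},&|\tau|\le\frac12,\\ S^3\setminus B(q,\pi(1-\tau)),&\frac12\le\tau<1.\end{cases}$$
Replacing $(x,\tau)$ by $(-x,-\tau)$ exchanges $p$ and $q$ and changes the sign of $\phi$. So this is a sweepout. By (6) and Theorem 2, there are at least four Willmore spheres with $I<4\pi/3$.

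**Embeddedness.** We prove a Li–Yau inequality by the monotonicity method of [S]. Let an immersed sphere pass $n$ times through a point $o$, and put $r=d_o$. Define
$$X=a(r)\nabla r,\qquad a(r)=k\cot(kr/2),$$
for $0<r<\pi/k$, and set $X=0$ for $r\ge\pi/k$. By Hessian comparison, $X$ is locally Lipschitz away from $o$.

We have $a'=-\frac12(k^2+a^2)$ and $a\,k\cot kr=\frac12(a^2-k^2)$. Hessian comparison therefore gives
$$\operatorname{div}_\Sigma X\ge-k^2+\langle X,\nu\rangle^2\quad\text{a.e.}$$
Since $a\sim2/r$ near $o$, the divergence theorem gives $\int\operatorname{div}_\Sigma X=\int H\langle X,\nu\rangle-4\pi n$. Using (2) and $\bar K\geq 1$, we obtain
$$4\pi n\le\int\big(k^2+\tfrac14H^2\big)\le k^2\int\big(\bar K+\tfrac14H^2\big)=\tfrac32(4\pi+I).$$
If $I<4\pi/3$, then $n<2$. ∎

## 6. Proof of Theorem 1(b)

Consider an immersed surface with induced metrics $\gamma_0$ and $\gamma$. The subscript $0$ refers to $g_0$. Write $d\mu=J\,d\mu_0$, so that $1\le J\le\frac32$.

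For a symmetric 2-tensor $S$, let $[S]$ be half the absolute difference of its eigenvalues with respect to $\gamma$. Define $[S]_0$ in the same way using $\gamma_0$. These are seminorms, and $I=\int[A]^2d\mu$. The eigenvalues $a^2,b^2$ of $\gamma$ relative to $\gamma_0$ lie in $[1,\frac32]$, so
$$[\gamma_0]=\frac{|a/b-b/a|}{2J}\le\frac\theta J,\qquad\text{where }\theta^2=\frac1{24}.$$

Let $\Gamma=\nabla^g-\nabla^{g_0}$. Then
$$A=NA_0-g(\Gamma(\cdot,\cdot),\nu),\qquad 1\le N\le\sqrt{3/2},\tag{9}$$
where $N^{-1}$ is the $g$-length of the covector $g_0(\nu_0,\cdot)$. Moreover,
$$g(\Gamma(X,X),\nu)=(\nabla^{g_0}_Xg)(X,\nu)-\tfrac12(\nabla^{g_0}_\nu g)(X,X).$$
So the last term of (9) has seminorm at most $\beta=3/16$.

**The sweepout.** Take the round balls $\Omega_{x,\tau}=\{y:\langle x,y\rangle\ge-\tau\}$. They form a sweepout whose limiting shapes are ellipsoids. A round sphere of radius $\rho$ has $A_0=\cot\rho\,\gamma_0$, so (9) gives $[A]\sqrt J\le\sqrt{3/2}\,(\theta|\cot\rho|+\beta)$. Hence
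$$I\le6\pi(\theta|\cos\rho|+\beta\sin\rho)^2\le6\pi(\theta^2+\beta^2)<0.48\pi .$$

**Condition (U).** For any surface,
$$[A_0^\circ]^2\ge-\det\nolimits_\gamma A_0^\circ=J^{-2}[A_0]_0^2 .$$
Combining this with (9) and Cauchy–Schwarz gives
$$[A_0]_0\le J[A]+J\beta+\tfrac12\theta|H_0|\le J[A]+\sqrt{\tfrac18\big(1+\tfrac14H_0^2\big)},\tag{10}$$
because $(9/32)^2+1/24<1/8$.

If the surface is totally umbilic for $g$, then (10) gives $K_0=1+\frac14H_0^2-[A_0]_0^2\ge\frac78$. The two induced metrics are uniformly equivalent, so Bonnet–Myers proves (U). Theorem 2 now gives at least four Willmore spheres with $I\le0.48\pi$.

**Embeddedness.** For each of these spheres, put $I_0=I_{g_0}$. Taking $L^2(d\mu_0)$ norms in (10) yields
$$\sqrt{I_0}\le\sqrt{0.72\pi}+\sqrt{(I_0+4\pi)/8}.$$
If $I_0\ge4\pi$, the right side is at most $(\sqrt{0.18}+\frac12)\sqrt{I_0}<\sqrt{I_0}$, which is impossible. So $I_0<4\pi$, and the sphere is embedded by (F1). ∎

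## 7. Proof of Theorem 3

Let $\mathcal K=\operatorname{span}\{1,\Theta_1,\Theta_2,\Theta_3\}\subset L^2(S^2)$.

### Part (i)

Lemma 6, applied to stationary flows, shows that Lemma 5 applies. By (F1), every subsequence has a further subsequence that converges to a round sphere or shrinks with round shape. This gives (1).

We can also arrange that
$$w_j\perp\mathcal K .\tag{11}$$
Indeed, the normal velocities of the four-parameter family of round spheres, in $S^3$ or in $\mathbb R^3$, form exactly $\mathcal K$. So for the limit sphere, the map from centre and radius to the $\mathcal K$-component of the graph function has a nondegenerate zero. The corresponding maps for $f_j$, rescaled if $f_j$ shrinks, converge to it in $C^1$. They therefore have nearby zeros.

### Part (ii)

Theorem 1 gives at least four spheres, so it remains to prove the upper bound. Put $h=(1+\delta P)\sigma^2$ and $g=g_0+\varepsilon h$, with $|\delta|\le1$. Write $s=\sin\rho$ and $c=\cos\rho$.

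**Step 1. Reduction, uniformly in the radius.** On $S^2\times(-\frac12,\frac12)$ define
$$\Psi(\Theta,y)=p\exp((\rho+sy)\Theta),\qquad G=s^{-2}\Psi^*g .$$
The quotient $d\Psi/s$ extends smoothly and nondegenerately to $\rho=0$ and $\rho=\pi$. So $G$ is a smooth family of metrics for $\rho\in[0,\pi]$.

Let $\mathcal J(w)$ be the $G$-energy of the graph $y=w(\Theta)$, and let $\mathcal J'$ be its $L^2(S^2)$-gradient. When $\varepsilon=0$, the point $w=0$ is critical, with Hessian
$$\int|(\nabla^2w)^\circ|^2=\frac12\int w\,\Delta(\Delta+2)w .$$
The operator $\Delta(\Delta+2)$ is an isomorphism from $C^{4,\alpha}\cap\mathcal K^\perp$ to $C^{0,\alpha}\cap\mathcal K^\perp$. For small $\varepsilon$, the implicit function theorem gives a unique small $w=w(\varepsilon,\delta,p,\rho)\perp\mathcal K$ with $\mathcal J'(w)\in\mathcal K$. It is smooth in all parameters. The smallness thresholds are uniform, because $(\delta,p,\rho)$ ranges over a compact set.

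Put $\Phi=\mathcal J(w)$. By (i), (11) and uniqueness, for small $\varepsilon$ every Willmore sphere with $I\le\Lambda$ is one of these graphs, with $\rho\in(0,\pi)$. By the chain rule, $(p,\rho)$ is then a critical point of $\Phi$.

The same sphere is also represented by $(-p,\pi-\rho)$, with graph function $-w(-\Theta)$. So it suffices to show that $\Phi$ has exactly eight critical points in $S^3\times(0,\pi)$.

**Step 2. $\Phi=O(\rho^6)$.** Choose a function $\varphi$ that vanishes to first order at $p$ and whose Hessian at $p$ is the Schouten tensor of $g$. Then $e^{2\varphi}g$ has zero Schouten tensor at $p$, and hence zero curvature there, since the dimension is three. In its normal coordinates $\xi$, it is Euclidean up to $O(|\xi|^3)$. These choices can be made smoothly in $(\varepsilon,\delta,p)$, using the orthonormalized frame $p\mathbf i,p\mathbf j,p\mathbf k$.

The map $\rho^{-1}\xi\circ\Psi$ extends smoothly to $\rho=0$, and equals $(1+y)\Theta$ when $\varepsilon=\rho=0$. As in the proof of (11), for small $\varepsilon$ and $\rho$, some Euclidean sphere in the coordinates $\xi/\rho$ is the graph of a small function $\hat w\perp\mathcal K$.

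By conformal covariance, this graph has $A^\circ=O(\rho^3)$ with respect to $G$, in every $C^k$ norm. By (3), $\mathcal J'(\hat w)=O(\rho^3)$. Uniform invertibility then gives $\|w-\hat w\|_{C^{4,\alpha}}=O(\rho^3)$. So the graph of $w$ also has $A^\circ=O(\rho^3)$, and $\Phi=O(\rho^6)$.

By symmetry, $\Phi=O((\pi-\rho)^6)$ near $\rho=\pi$. Also $\Phi\ge0$, and $\Phi=0$ when $\varepsilon=0$. Taylor's theorem therefore gives
$$\Phi=\varepsilon^2F,\qquad F=s^6\,\Xi(\varepsilon,\delta,p,\rho),\tag{12}$$
with $\Xi$ smooth up to $\rho=0$ and $\rho=\pi$.

(This differs from the leading term $\frac\pi5|\mathrm{Ric}^\circ|^2\rho^4$ stated in [CM, Lemma 4.2]. That term is incompatible with conformal invariance, since conformally flat metrics have small totally umbilic spheres.)

**Step 3. The leading term.** Norms and derivatives now refer to the unit sphere $S^2$, and products of 1-forms are symmetric products. In polar coordinates $x=p\exp(\rho\Theta)$, write
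$$h=h_{\rho\rho}\,d\rho^2+2\,d\rho\,b+s^2\hat h,$$
where $b$ is a 1-form and $\hat h$ is a symmetric 2-tensor on $S^2$.

The level sets of $\rho$ have second fundamental form $(\partial_\rho\gamma-2\operatorname{sym}\nabla^\gamma(\varepsilon b))/2N$, where $\gamma$ is the induced metric and $N$ is the lapse. So the $\varepsilon$-derivative of their $A^\circ$ at $\varepsilon=0$ is
$$B[h]=\big(\tfrac12s^2\partial_\rho\hat h-\operatorname{sym}\nabla b\big)^\circ .$$
For the graph of $w$, the derivative is $B[h]-s(\nabla^2\partial_\varepsilon w)^\circ$. The equation $\mathcal J'(w)\in\mathcal K$ says, to first order, that this tensor is orthogonal to all trace-free Hessians. Let $\Pi$ be the $L^2$-projection onto their orthogonal complement. Then
$$F|_{\varepsilon=0}=\frac1{2s^2}\|\Pi B[h]\|_{L^2}^2 .\tag{13}$$

Put $u=\Theta_1$ and $\kappa=\Theta_2\,d\Theta_3-\Theta_3\,d\Theta_2$. The form $\kappa$ is Killing and orthogonal to $du$, and $|\kappa|^2=|du|^2=1-u^2$. Quaternion multiplication gives
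$$\sigma=u\,d\rho+s\zeta,\qquad\zeta=c\,du-s\kappa .$$
For the tensor $\sigma^2$, we thus have $\hat h=\zeta^2$ and $b=su\zeta$.

Set $E=\frac12(du^2-\kappa^2)$ and $M=du\,\kappa$. Then $(\nabla(u\,du))^\circ=E$ and $\operatorname{sym}\nabla(u\kappa)=M$. Therefore
$$B[\sigma^2]=-s^2\big(2scE+(c^2-s^2)M\big)-s(cE-sM)=-sc(1+2s^2)E+2s^4M .$$

The tensor $E$ is the trace-free Hessian of $u^2/2$, so $\Pi E=0$. The function $\operatorname{div}\operatorname{div}M$ is invariant under rotations about the $\Theta_1$-axis and odd under reflections in planes containing that axis. It therefore vanishes, so $\Pi M=M$. Since $|M|^2=\frac12(1-u^2)^2$, (13) gives
$$\Xi(0,0,p,\rho)=\int_{S^2}(1-u^2)^2=\frac{32\pi}{15}.\tag{14}$$

At $\rho=\pi/2$ we have $\zeta=-\kappa$, and hence
$$B[P\sigma^2]=2PM+\tfrac12(\partial_\rho P)(\kappa^2)^\circ+u\,(dP\,\kappa)^\circ .$$
By (13),
$$\partial_\delta F(0,0,p,\tfrac\pi2)=\int\langle2M,B[P\sigma^2]\rangle=\int\Big(2P(1-u^2)^2+u(1-u^2)\langle dP,du\rangle\Big).$$
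In this integral we may replace $P(p\Theta)$ by its average under rotations about the $\Theta_1$-axis. Since $P(x\mathbf i)=-P(x)$, that average is
$$u^2P(p\mathbf i)+\tfrac12(1-u^2)\big(P(p\mathbf j)+P(p\mathbf k)\big)=-u^2P(p).$$
Consequently
$$\partial_\delta F(0,0,p,\tfrac\pi2)=-4P(p)\int u^2(1-u^2)^2=-\frac{128\pi}{105}P(p).\tag{15}$$

**Step 4. Counting.** By (12),
$$\partial_\rho F=s^5(6c\,\Xi+s\,\partial_\rho\Xi).$$
By (14), for small $\varepsilon$ and $\delta$ the bracket is $C^1$-close on $[0,\pi]$ to a positive multiple of $\cos\rho$. It therefore has exactly one zero $\rho_*(\varepsilon,\delta,p)$. This zero is smooth in the parameters and equals $\pi/2$ when $\varepsilon=\delta=0$.

The critical points of $F$ thus correspond to those of $\chi(p)=F(\varepsilon,\delta,p,\rho_*)$. When $\delta=0$ the metric is left-invariant, so $\chi$ is a constant $\chi_0(\varepsilon)$. By (15),
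$$\frac{\chi-\chi_0(\varepsilon)}{\delta}\longrightarrow-\frac{128\pi}{105}P\quad\text{in }C^2(S^3)\quad\text{as }(\varepsilon,\delta)\to0 .$$

The quadratic form $P$ has distinct eigenvalues. Its restriction to $S^3$ therefore has exactly eight critical points, all nondegenerate. So for small $\varepsilon,\delta\neq0$, the function $\chi$, and hence $\Phi$, has exactly eight critical points. ∎
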